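\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,booktabs,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator\osc{osc}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\arccot{arccot}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\theoremstyle{plain}
\newtheorem{fthm}{Theorem}[section]
\newtheorem{flemma}{Lemma}[section]
\newtheorem{fprop}{Proposition}[section]
\newtheorem{fcor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{fdefi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{frmk}{Remark}[section]

\begin{document}

\title{On the Interior Regularity of General Inverse $\sigma_k$ Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact interior regularity threshold for every real or complex Hessian equation defined by a strictly right-Noetherian polynomial. Let $m$ be the greatest number of coinciding terms among the largest real roots of the polynomial and of its derivatives. We prove that a $C^{1,\alpha}$ viscosity solution is smooth if $\alpha>(m-1)/(m+1)$, and that this exponent cannot be lowered. As a consequence, the regularity theorem of Urbas holds for the complex Monge--Amp\`ere equation with the optimal range $\alpha>1-2/n$, and any $\alpha>0$ suffices for the J-equation and the supercritical deformed Hermitian--Yang--Mills equation. Over the reals, we classify the equations of this type that have a purely interior Hessian estimate: they are exactly those with $m=1$.
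\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a domain in $\K^n$, where $\K=\R$ or $\C$. We write $Hu=D^2u$ in the real case and $Hu=2(u_{i\bar j})$ in the complex case, so that $H|z|^2=2I$ in both. We study the local regularity of solutions to
\begin{equation}\label{eq:main}
b_k\hat\sigma_k(Hu)+b_{k-1}\psi\,\hat\sigma_{k-1}(Hu)+\cdots+b_0\psi^k=0,\qquad 2\le k\le n .
\end{equation}
Here $\hat\sigma_j=\sigma_j/\binom nj$ is the normalized elementary symmetric polynomial of the eigenvalues, the $b_j$ are real constants with $b_k>0$, and $\psi$ is a smooth positive function. When $k=n$, this is a \emph{general inverse $\sigma_k$ equation} in the terminology of Lin \cite{Lin1,Lin2}. We also allow $k<n$. Suitable coefficients give the Monge--Amp\`ere, Hessian and Hessian quotient equations, the special Lagrangian equation, the J-equation, and the deformed Hermitian--Yang--Mills (dHYM) equation.

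These equations are not uniformly elliptic, and their weak solutions can be singular. This raises two classical problems: which of the equations have only smooth solutions, and, for the others, how much regularity forces a solution to be smooth? So far the equations have been treated one family at a time.

In the real case, Heinz \cite{He} proved an interior Hessian estimate for the Monge--Amp\`ere equation in the plane. Pogorelov \cite{Po} showed that it fails for $n\ge3$, and Urbas \cite{U2} that it fails for $\sigma_k$ with $k\ge3$. Urbas \cite{U1,U3} also found the threshold for these equations: $C^{1,\alpha}$ solutions are smooth if $\alpha>1-2/k$. Interior estimates were proved for the critical and supercritical special Lagrangian equation by Warren--Yuan \cite{WaY} and Wang--Yuan \cite{WY}, and for $\sigma_2$ by Warren--Yuan \cite{WaY}, Shankar--Yuan \cite{SY} and, in all dimensions, Li--Wu \cite{LW}. Lu \cite{Lu} showed that $\sigma_n/\sigma_l$ has an interior estimate exactly when $n-l\le2$. For recent work on other quotients see \cite{DZ,QY,Wu}, and for Pogorelov type estimates for sums of Hessian operators see \cite{DXZ}.

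Less is known in the complex case. B\l ocki \cite{Bl} gave singular solutions of the complex Monge--Amp\`ere equation in $C^{1,1-2/n}$, and B\l ocki--Dinew \cite{BD} proved that $W^{2,q}$ solutions with $q>n(n-1)$ are smooth. The complex analogue of the H\"older criterion of Urbas is a long-standing question; see \cite{DGZ} for this circle of problems. Li--Li--Zhang \cite{LLZ} obtained it for $\alpha$ close to $1$. Very recently, Chen--Hu--Sheng \cite{CHS} and Hu--Sheng \cite{HS} proved interior estimates of Pogorelov type for this equation.

In this paper we solve both problems for the whole family \eqref{eq:main} in Lin's stability class. We attach to \eqref{eq:main} the polynomials
\[
p(x)=\sum_{j=0}^kb_jx^j,\qquad P(\lambda)=\sum_{j=0}^kb_j\hat\sigma_j(\lambda),\quad\lambda\in\R^n,
\]
and call $P$ the \emph{polarization} of $p$ in $n$ variables.

\begin{fdefi}[Lin \cite{Lin1}]
The polynomial $p$ is \emph{right-Noetherian} if, for $0\le j<k$, the derivative $p^{(j)}$ has a largest real root $x_j=x_j(p)$, and $x_0\ge x_1\ge\cdots\ge x_{k-1}$. It is \emph{strictly right-Noetherian} if, in addition, $x_0>x_1$.
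\end{fdefi}

Lin's idea is that these roots control the multivariate geometry. For strictly right-Noetherian $p$, the component $\A$ of $\{P>0\}$ containing the large positive diagonal is convex, and two such components can be compared by comparing roots. In \cite{Lin2} he used this to solve \eqref{eq:main} on K\"ahler manifolds from a $C$-subsolution. He also stratified the space of equations by the coincidences among the $x_j$, and remarked that the role of the strata was not understood. We show that they determine the local regularity.

\begin{fdefi}
The \emph{multiplicity} $m=m(p)$ is the greatest number of equal terms in the list $x_0,\dots,x_{k-1}$. The \emph{critical exponent} is $\alpha_*=(m-1)/(m+1)$.
\end{fdefi}

Throughout, $p$ is strictly right-Noetherian with $x_{k-1}\ge0$. For constant $\psi$ the last condition loses nothing, since adding a multiple of $|z|^2$ to $u$ translates all the roots. A continuous function $u$ is a \emph{viscosity solution} of \eqref{eq:main} if $H\phi\in\psi\overline\A$ wherever a $C^2$ function $\phi$ touches $u$ from above, and $H\phi\notin\psi\A$ wherever it touches $u$ from below.

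\begin{fthm}[Regularity]\label{T:reg}
Let $\K=\R$ or $\C$. If $u\in C^{1,\alpha}(\Omega)$ is a viscosity solution of \eqref{eq:main} and $\alpha>\alpha_*$, then $u\in C^\infty(\Omega)$.
\end{fthm}

\begin{fthm}[Interior estimate]\label{T:real}
Let $\K=\R$, $\psi\equiv1$ and $m=1$. Then every viscosity solution of \eqref{eq:main} is smooth. For a solution on $B_R$,
\[
|D^2u(0)|\le\exp\Bigl(C\bigl(1+R^{-2}\osc_{B_R}u\bigr)^2\Bigr),\qquad C=C(n,p).
\]
\end{fthm}

\begin{fthm}[Singular solutions]\label{T:sing}
Let $\psi\equiv1$, and suppose that $\K=\C$ or $m\ge2$. Then \eqref{eq:main} has a viscosity solution in a ball which belongs to $C^{1,\alpha_*}$ but to no $C^{1,\alpha}$ with $\alpha>\alpha_*$. When $m=1$, this means that it is Lipschitz and not $C^1$.
\end{fthm}

\begin{frmk}\label{R:table}
The multiplicity is easy to compute.
\begin{center}
\begin{tabular}{lll}
\toprule
Equation & $p(x)$ & $m$\\
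\midrule
Monge--Amp\`ere, $k$-Hessian & $x^k-1$ & $k-1$\\
Hessian quotient, J-equation & $x^k-x^l$ & $\max(1,k-l-1)$\\
Krylov type \cite{Kr} & $x^k-\sum_{j\le l}c_jx^j$, $c_j\ge0$, $c_l>0$ & $\max(1,k-l-1)$\\
Sum of two Hessians & $x^k+cx^{k-1}-1$, $c>0$ & $\max(1,k-2)$\\
Real-rooted equations & real-rooted, $x_0$ simple & $1$\\
\bottomrule
\end{tabular}
\end{center}
The last line contains the special Lagrangian and dHYM equations $\sum_i\arccot\lambda_i=\theta$ with $0<\theta\le\pi$ (and $n\ge3$ if $\theta=\pi$). For these, $x_j=\cot(\theta/(n-j))$.
\end{frmk}

\begin{fcor}[Complex equations]
Let $f$ be smooth and positive. A $C^{1,\alpha}$ viscosity solution of $\det(u_{i\bar j})=f$ is smooth if $\alpha>1-2/n$. The same holds for the complex equation $\sigma_k=f$ if $\alpha>1-2/k$, for the complex equation $\sigma_k/\sigma_l=f$ if $\alpha>\max(0,1-2/(k-l))$, and for the J-equation and the critical or supercritical dHYM equation if $\alpha>0$. All these ranges are optimal.
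\end{fcor}

\begin{fcor}[Real equations]\label{C:real}
Let $\K=\R$ and $\psi\equiv1$. Smooth solutions of \eqref{eq:main} satisfy an interior Hessian bound in terms of their $C^1$ norm if and only if $x_0>x_1>\cdots>x_{k-1}$.
\end{fcor}

For $k=n$, this is the generic stratum of \cite{Lin2}. As an example, $\sigma_3+c\sigma_2=1$ with $c>0$ has an interior estimate in every dimension, while $\sigma_3=1$ and $\sigma_4+c\sigma_3=1$ do not. The existence of an interior estimate is not new for the particular equations cited above, and Theorem~\ref{T:real} gives one proof for all of them. For each fixed phase it also replaces the powers $2n-2$ (supercritical) and $2n-4$ (critical) in the exponential bounds of \cite{WY} by $2$. We do not know whether the power $2$ is optimal.

The proofs have an algebraic part and an analytic part. The algebraic part shows that a point of $\A$ of size $L$ stays at distance at least $cL^{-m}$ from every asymptotic hyperplane of $\A$. A M\"obius transformation reduces the main case to Lin's comparison of roots. For the analytic part, let $u_r$ be an average of $u\in C^{1,\alpha}$ at scale $r$. By convexity $u_r$ is a subsolution. Its Hessian has size $r^{\alpha-1}$, so it is a $C$-subsolution in the sense of \cite{G1,Sz} with margin $r^{m(1-\alpha)}$. This margin exceeds $u_r-u=O(r^{1+\alpha})$ exactly when $\alpha>\alpha_*$. The real case $m=1$ is borderline, and there we gain by summing over many scales.

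Several analytic ingredients have predecessors. The use of normalized averaging errors in place of $\Delta u$ goes back to Bedford--Taylor \cite{BT} and appears in \cite{BD}. Hu--Sheng \cite{HS} use Green-function averages for the complex Monge--Amp\`ere equation, and theirs is the closest work to Section~\ref{S:lap}. The plan of building a barrier and then applying the Pogorelov estimate of Chou--Wang \cite{CW} was used for $\sigma_2$ by Mooney \cite{Mo}. The summation over scales resembles the classical proof of strict convexity for the Monge--Amp\`ere equation in the plane.

The paper is arranged in the following way. In Section~\ref{S:pre}, we recall Lin's theorems and prove the algebraic inequalities. In Section~\ref{S:est}, we derive the a priori estimates and prove Theorem~\ref{T:reg}. In Section~\ref{S:fin}, we prove Theorem~\ref{T:real} and construct the singular solutions.

\section{Preliminaries}\label{S:pre}

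Unless stated otherwise, $c$ and $C$ denote positive constants depending on $n$ and $p$. We write $\one=(1,\dots,1)$, and $\lambda_{;i}$ for $\lambda$ with the $i$-th entry deleted. The point with $j$ entries $L$ followed by $n-j$ entries $y$ is $(L^j,y^{n-j})$. We use two standard facts about the G\aa rding cone $\Gamma_k$. On $\overline{\Gamma_k}$ with $k\ge2$ we have $|\lambda|\le\sigma_1(\lambda)$, and $\lambda_k+\dots+\lambda_n\ge0$ when $\lambda_1\ge\dots\ge\lambda_n$. We also use Newton's inequality in the following form.
\begin{itemize}
\item[(N)] If $\nu$ is a real vector with $\sigma_j(\nu)=0$, then either $\sigma_{j-1}(\nu)\sigma_{j+1}(\nu)<0$ or $\nu$ has fewer than $j$ nonzero entries.
\end{itemize}

\subsection{Background on Right-Noetherian Polynomials}

In this subsection, up to Lemma~\ref{L:deg}, $p$ is any right-Noetherian polynomial of degree $1\le k\le n$ with positive leading coefficient. For $I\subset\{1,\dots,n\}$, let $P_I$ be the corresponding partial derivative of $P$, and set
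\[
\A_p=\{\lambda\in\R^n: P_I(\lambda)>0\text{ for all }|I|<k\}.
\]
For example, $\A_{x^k}=\Gamma_k$. By Taylor's formula, $\A_p$ is preserved when entries are increased, so it is connected. Likewise $\overline{\A_p}=\{P_I\ge0\text{ for all }I\}$, and $\A_p$ is the interior of this set. We have $P_I(x\one)=\frac{(n-|I|)!}{n!}p^{(|I|)}(x)$, so $x\one\in\A_p$ if and only if $x>x_0$.

The derivative $P_1$ is the polarization of $p'/n$ in $n-1$ variables. We always regard $\A_{p^{(j)}}$ as a subset of $\R^{n-j}$. Since $P$ is affine in each variable, induction on $j<k$ gives
\begin{equation}\label{eq:proj}
\lambda'\in\A_{p^{(j)}}\iff(L^j,\lambda')\in\A_p\ \text{ for some, equivalently all large, } L.
\end{equation}

The following statements are the Positivstellensatz, convexity and $\Upsilon$-dominance theorems of \cite{Lin1}. They are restated in \cite[Lemma 2.1 and Theorems 2.1--2.3]{Lin2}.

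\begin{fthm}[Lin \cite{Lin1}]\label{T:Lin}
Let $p$ and $q$ have degree $n$ and positive leading coefficients.
\begin{enumerate}
\item The set $\{P>0\}$ has a connected component contained in a translate of $\Gamma_n$ if and only if $p$ is right-Noetherian. In that case the component is $\A_p$.
\item If $p$ is strictly right-Noetherian, then $\A_p$ is convex.
\item If $p,q$ are right-Noetherian and $x_j(q)\ge x_j(p)$ for all $j$, then $\A_q\subset\A_p$.
\end{enumerate}
\end{fthm}

The extension to lower degree is part of the theory of Fang--Ma \cite{FM1,FM2}. We include a short derivation from Theorem~\ref{T:Lin}.

\begin{flemma}\label{L:deg}
For right-Noetherian polynomials of a common degree $k\le n$, the set $\A_p$ is a connected component of $\{P>0\}$, and {\rm(2)} and {\rm(3)} hold.
\end{flemma}

\begin{proof}
Let $k<n$. For large $R$, define $p^R$ by $(p^R)^{(k)}=k!\,b_k(1+x/R)^{n-k}$ and $(p^R)^{(j)}(x_j)=0$ for $j<k$. It is right-Noetherian of degree $n$ with roots $x_0,\dots,x_{k-1},-R,\dots,-R$, and $p^R\to p$ as $R\to\infty$. For $|I|\ge k$, the derivative $P^R_I$ is a positive multiple of $\prod_{i\notin I}(\lambda_i+R)$. Hence a point of $\A_p$ lies in $\A_{p^R}$ for all large $R$, and a point lying in $\A_{p^R}$ for arbitrarily large $R$ lies in $\overline{\A_p}$. So (2) and (3) pass to the closures, and then to their interiors.

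Suppose that $\lambda\in\overline{\A_p}$ and $P(\lambda)>0$. Take a ball $B$ about $\lambda$ with $P>0$ on $\overline B$. For large $R$, we have $P^R>0$ on $B$, and $B$ meets $\A_{p^R}$. Thus $B\subset\A_{p^R}$. It follows that $B\subset\overline{\A_p}$ and $\lambda\in\A_p$.
\end{proof}

We now return to our standing assumptions and write $\A=\A_p$. The polynomial $\tilde p=p-p(x_1)$ has roots $x_1,x_1,x_2,\dots,x_{k-1}$, and $p(x_1)<0$. By Lemma~\ref{L:deg}, $\overline\A\subset\A_{\tilde p}$. Comparing with $(x-x_0)^k$ and $(x-x_{k-1})^k$, we obtain
\begin{equation}\label{eq:cone}
x_0\one+\Gamma_k\subset\A,\qquad\overline\A\subset x_{k-1}\one+\Gamma_k\subset\Gamma_k,\qquad P_i>0\text{ on }\overline\A .
\end{equation}
In particular, $\partial\A$ is a smooth hypersurface contained in $\{P=0\}$.

\subsection{Slices and the Distance to the Subsolution Cone}

\begin{flemma}\label{L:slice}
Let $L>x_0$ and $p_L(x)=p(x)+(L-x)p'(x)/n$. Then $p_L$ is right-Noetherian of degree $\min(k,n-1)$, and
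\[
\A_{p_L}=\{\lambda'\in\R^{n-1}:(L,\lambda')\in\A\}.
\]
Its roots $y_j(L)$ lie in $[x_{j+1},x_j]$ for $j\le k-2$. If $k<n$, then $y_{k-1}(L)=\frac{(n-k+1)x_{k-1}-L}{n-k}$.
\end{flemma}

\begin{proof}
The polarization of $p_L$ in $n-1$ variables is $P(L,\cdot)$. Its leading coefficient is $b_k(1-k/n)$ if $k<n$ and $b_k(L-x_{n-1})$ if $k=n$. We have
\begin{equation}\label{eq:slice}
np_L^{(j)}(x)=(n-j)p^{(j)}(x)+(L-x)p^{(j+1)}(x).
\end{equation}
This is positive for $x_j<x\le L$. It is also positive for $x>L$, because $p^{(j)}$ has degree at most $n-j$ and positive Taylor coefficients at $L$. For $j\le k-2$, it is nonpositive at $x=x_{j+1}$. This locates $y_j$ for $j\le k-2$, and $y_{k-1}\le x_{k-1}$ is computed directly. So $p_L$ is right-Noetherian.

The slice of $\A$ lies in $\A_{p_L}$ by definition. Conversely, $\{L\}\times\A_{p_L}$ is a connected subset of $\{P>0\}$ containing $L\one\in\A$, so it lies in $\A$.
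\end{proof}

The next lemma is a version of $\Upsilon$-dominance inside a box. It applies to polynomials of different degrees.

\begin{flemma}\label{L:box}
Let $q$ and $\tilde q$ be right-Noetherian of degree at most $N$, with regions in $\R^N$, and let $L>\max(x_0(q),x_0(\tilde q))$. Suppose that every point $(L^j,y^{N-j})\in\A_q$ with $0\le j<N$ and $y<L$ lies in $\overline{\A_{\tilde q}}$. Then $\A_q\cap(-\infty,L)^N\subset\A_{\tilde q}$.
\end{flemma}

\begin{proof}
Put $\xi_i=1/(L-\lambda_i)$ and $Q^*(\xi)=\xi_1\cdots\xi_NQ(\lambda)$, where $Q$ is the polarization of $q$. Then $Q^*$ is the polarization of a polynomial $q^*$ of degree $N$ with leading coefficient $q(L)>0$.

The set $\A_q\cap(-\infty,L)^N$ is connected. It is bounded, since $\sigma_1$ is bounded below on $\A_q$. So its image stays away from the walls of $\Gamma_N$, and by Lemma~\ref{L:deg} the image is a component of $\{Q^*>0\}$. By Theorem~\ref{T:Lin}(1), $q^*$ is right-Noetherian and the image is $\A_{q^*}$. Applying \eqref{eq:proj} to $q^*$ gives
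\[
x_j(q^*)=\frac1{L-Y_j},\qquad Y_j=\inf\{y:(L^j,y^{N-j})\in\A_q\}.
\]
The same holds for $\tilde q$. The hypothesis says that $x_j(q^*)\ge x_j(\tilde q^*)$ for all $j$, and Theorem~\ref{T:Lin}(3) finishes the proof.
\end{proof}

\begin{fprop}\label{P:gap}
For all large $L$ and all $\lambda\in\A\cap(-\infty,L)^n$, we have $\lambda_{;1}-cL^{-m}\one\in\A_{p'}$.
\end{fprop}

\begin{proof}
Let $t=cL^{-m}\le1$. Since $\lambda_{;1}\in\A_{p_L}$, we apply Lemma~\ref{L:box} to $p_L$ and $p'(x-t)$ in $n-1$ variables. We must show, for $1\le j\le n-1$ and $y<L$, that
\begin{equation}\label{eq:two}
(L^j,y^{n-j})\in\A\quad\Longrightarrow\quad(L^{j-1},y^{n-j})-t\one\in\overline{\A_{p'}} .
\end{equation}

\emph{Case $j\le k-1$.} Define
\[
Y(L)=\inf\{y:(L^j,y^{n-j})\in\A\},\qquad Y'(L)=\inf\{y:(L^{j-1},y^{n-j})\in\A_{p'}\}.
\]
By \eqref{eq:proj}, both are at least $x_j$ and tend to $x_j$ as $L\to\infty$. They are zeros of $P(L^j,y^{n-j})$ and $P_1(L^j,y^{n-j})$, respectively.

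Let $i_0+1,\dots,i_1$ be the indices $i$ with $x_i=x_j$. Then $i_0\ge0$ by strictness, and $1\le j-i_0\le m$. Put $\pi_i=\frac{(n-i)!}{n!}p^{(i)}$. For $i_0<i\le j$, the polynomial $\pi_i$ vanishes at $x_j$ to order $i_1+1-i$ and is positive to the right of $x_j$. Also $\pi_{i_0}(x_j)<0$. Let $\ell=L-y$, $\eta=y-x_j$ and $\mu=i_1+1-j\ge1$. As $L\to\infty$ and $\eta\to0^+$, Taylor's formula gives
\begin{align*}
P(L^j,y^{n-j})&=\sum_{i=0}^j\binom ji\ell^i\pi_i(y)=(A+o(1))L^j\eta^\mu-(B+o(1))L^{i_0},\\
j\ell P_1(L^j,y^{n-j})&=\sum_{i=0}^ji\binom ji\ell^i\pi_i(y)=(jA+o(1))L^j\eta^\mu-(i_0B+o(1))L^{i_0},
\end{align*}
with constants $A,B>0$. Indeed, a term with $i_0<i<j$ is $O\bigl((\eta/L)^{j-i}L^j\eta^\mu\bigr)$, and a term with $i<i_0$ is $O(L^{i_0-1})$. Therefore
\[
(Y-x_j)^\mu=\Bigl(\frac BA+o(1)\Bigr)L^{i_0-j},\qquad(Y'-x_j)^\mu=\Bigl(\frac{i_0}j\cdot\frac BA+o(1)\Bigr)L^{i_0-j}.
\]
Since $i_0<j$, we get $Y(L)-Y'(L-1)\ge cL^{-(j-i_0)/\mu}\ge cL^{-m}$. This gives \eqref{eq:two}.

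\emph{Case $j\ge k$.} By \eqref{eq:cone}, $L^{-1}(L^j,y^{n-j})$ lies in the compact set of points $\nu=(1^j,\zeta^{n-j})\in\overline{\Gamma_k}$ with $\zeta\le1$. For such a point, $\nu_{;1}\in\overline{\Gamma_{k-1}}$. We claim that $\sigma_{k-1}(\nu_{;1})>0$. This is clear if $\zeta\ge0$. If $\zeta<0$ and $\sigma_{k-1}(\nu_{;1})=0$, then $\sigma_k(\nu_{;1})=\sigma_k(\nu)\ge0$ and $\sigma_{k-2}(\nu_{;1})\ge0$. This contradicts (N), because $\nu_{;1}$ has $n-1\ge k$ nonzero entries. By compactness, $(L^{j-1},y^{n-j})-cL\one\in\Gamma_{k-1}$. As $x_1\one+\Gamma_{k-1}\subset\A_{p'}$, we obtain \eqref{eq:two} for large $L$.
\end{proof}

\subsection{Supporting Hyperplanes}

We identify a symmetric subset of $\R^n$ with the set of symmetric or Hermitian matrices whose eigenvalues lie in it. Convexity is preserved under this identification. By the Schur--Horn theorem, the diagonal of a matrix in $\A$ or $\overline\A$ lies in the same set. Write $a\cdot W=\tr(aW)$, and let $\N$ be the compact set of matrices $a$ with $\tr a=1$ and $a\cdot Y\ge0$ for all $Y\in\overline{\Gamma_k}$. For $a\in\N$, define
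\[
h(a)=\inf_{W\in\A}a\cdot W,\qquad G_a(W)=a\cdot W-h(a),\qquad\tau(a)=\min\{a\cdot Y:Y\in\overline{\Gamma_k},\ \tr Y=1\}.
\]
By \eqref{eq:cone}, $x_{k-1}\le h\le x_0$. The function $h$ is concave and upper semicontinuous. By separation, $W\in\overline\A$ if and only if $G_a(W)\ge0$ for all $a\in\N$, and $W\notin\A$ if and only if $G_a(W)\le0$ for some $a\in\N$.

\begin{fprop}\label{P:dich}
There are constants $c_1,q_1,L_1>0$ with the following property. If $L\ge L_1$, $a\in\N$, $W\in\overline\A$ and $|W|\le L$, then
\[
G_a(W)\ge c_1L^{-m}\qquad\text{or}\qquad\tau(a)\ge L^{-q_1}.
\]
\end{fprop}

\begin{proof}
We first show that $G_a(W)\ge cL^{-m}$ when $\tau(a)=0$. After a translation, we may assume that $x_{k-1}=0$, that is, $b_{k-1}=0$.

Suppose that $a$ is singular. Take $a$ diagonal with first entry $0$. By \eqref{eq:proj}, $a\cdot(0,\lambda')\ge h(a)$ for all $\lambda'\in\overline{\A_{p'}}$. The claim follows from Proposition~\ref{P:gap}, applied to the diagonal of $W$.

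Suppose that $a>0$. Choose $Y\in\overline{\Gamma_k}\setminus\{0\}$ with $a\cdot Y=0$. Then $Y$ has a negative eigenvalue. If $\sigma_{k-1}(Y)=0$, then $\sigma_k(Y)=0$ by Maclaurin's inequality. By (N), all $\sigma_j(Y)$ with $j\ge k-1$ would then vanish, which forces $Y\ge0$. Hence $\sigma_{k-1}(Y)>0$. For $R\ge1$, choose $s\in[0,x_0]$ with $RY+sI\in\partial\A$. Then
\[
0=P(RY+sI)\ge kb_k\,sR^{k-1}\hat\sigma_{k-1}(Y)-O(R^{k-2}),
\]
so $s\to0$ as $R\to\infty$. Since $h(a)\le a\cdot(RY+sI)=s$, we get $h(a)=0$.

Let $l$ be the last index with $x_l>0$, so that $k-1-l\le m$. For small $\epsilon$, the roots of $x^k-\epsilon x^l$ are at most those of $p$. By Lemma~\ref{L:deg}, $\hat\sigma_k(W)\ge\epsilon\hat\sigma_l(W)$. The polynomial $t\mapsto\hat\sigma_k(W-tI)$ has $k$ positive roots, and the sum of their reciprocals is $k\hat\sigma_{k-1}/\hat\sigma_k$. So $W-tI\in\overline{\Gamma_k}$ for $t=\hat\sigma_k/(k\hat\sigma_{k-1})$. By the Newton--Maclaurin inequalities,
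\[
G_a(W)=a\cdot W\ge\frac{\epsilon\hat\sigma_l(W)}{k\hat\sigma_{k-1}(W)}\ge\frac\epsilon k\,\hat\sigma_1(W)^{-(k-1-l)}\ge cL^{-m}.
\]

Now put $c_1=c/2$. For large $L$, the pairs $(a,W)\in\N\times\overline\A$ with $|W|\le L$ and $G_a(W)\le c_1L^{-m}$ form a nonempty compact set, on which $\tau(a)>0$. The minimum of $\tau(a)$ over this set is a positive function of $L$. It is semialgebraic by the Tarski--Seidenberg theorem, so it is at least $L^{-q_1}$ for some $q_1$ and all large $L$.
\end{proof}

For the real case we need a finer statement when $m=1$. Define
\[
F(W)=\sup\{t:W-tI\in\A\}.
\]
By \eqref{eq:cone} and the implicit function theorem, $F$ is smooth. It is concave, $\partial\A=\{F=0\}$, and $G_a\ge F$ for all $a\in\N$. For $W\in\partial\A$, the matrix $a=DF(W)$ is positive definite, lies in $\N$, and satisfies $G_a(W)=0$. If $W$ is diagonal with $\lambda_1\ge\dots\ge\lambda_n$, then $a$ is diagonal with entries $F_1\le\dots\le F_n$.

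\begin{flemma}\label{L:ell}
If $m=1$, then $F_i(\lambda)\ge c/(1+(\lambda_i)_+^2)$ for all $\lambda\in\partial\A$ and all $i$.
\end{flemma}

\begin{proof}
For $j\le k-2$, the point $x_{j+1}$ is a simple root of $p^{(j+1)}$ and $p^{(j)}(x_{j+1})<0$. So \eqref{eq:slice} gives $y_j(L)=x_{j+1}+(\kappa_j+o(1))/L$ with $\kappa_j>0$. Together with the formula for $y_{k-1}$, this shows that $y_j(2L)\le y_j(L)-c/L$ for all $j$ and all $L\ge L_0$.

Suppose that $\lambda_i=L\ge L_0$. By Lemmas~\ref{L:deg} and~\ref{L:slice}, $(2L,\lambda_{;i}-\frac cL\one)\in\overline\A$. Concavity gives $LF_i-\frac cL(1-F_i)\ge0$, as required.

Suppose that $\lambda_i<L_0$. The function $F(\lambda+te_i)$ is bounded for $t\ge0$, because $\overline\A\subset\Gamma_2$. So for some $t>0$, the point $\lambda+te_i-F(\lambda+te_i)\one\in\partial\A$ has $i$-th entry $L_0$. By concavity, $F_i(\lambda)\ge F_i(\lambda+te_i)\ge c/(1+L_0^2)$.
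\end{proof}

\begin{fprop}\label{P:rank}
Let $\K=\R$ and $m=1$. There are $\theta_0,\beta\in(0,1)$ with the following property. Let $e,\nu$ be unit vectors with $|e-\nu|\le\theta_0$, and let $a\in\N$ and $s>0$ satisfy $a(e,e)\le s\le\beta^2$. Then
\[
G_a(W)+sW(\nu,\nu)\ge\beta\sqrt s\qquad\text{for all }W\in\overline\A .
\]
\end{fprop}

\begin{proof}
Let $\theta_0=\frac12(2n+2)^{-1/2}$. We first show that, for some $c_*\in(0,1)$,
\begin{equation}\label{eq:star}
DF(V)(e,e)\ge\frac{c_*}{1+V(\nu,\nu)_+^2}\qquad\text{for }V\in\partial\A .
\end{equation}
Take $V$ diagonal with $\lambda_1\ge\dots\ge\lambda_n$, and let $J=\{i<k:\lambda_i>2V(\nu,\nu)_+\}$. Since $(1^k,(-c)^{n-k})\in\Gamma_k$ for small $c$ and $DF(V)\in\N$, we have $F_i\ge c$ for $i\ge k$. By Lemma~\ref{L:ell}, $F_i\ge c/(1+V(\nu,\nu)_+^2)$ for every $i\notin J$. So it suffices to show that the component of $e$ outside $J$ has length at least $\theta_0$.

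We may assume that $J=\{1,\dots,r\}$ with $r\ge1$. Put $\rho=\sum_{i>r}\nu_i^2$. Since $\lambda_n\ge-n\lambda_k\ge-n\lambda_r$,
\[
\tfrac12\lambda_r>V(\nu,\nu)\ge(1-\rho)\lambda_r-n\rho\lambda_r .
\]
Hence $\sqrt\rho>2\theta_0$, and \eqref{eq:star} follows.

Now let $\beta^2=c_*/15$, $Z=\beta/\sqrt s\ge1$ and $\zeta=W(\nu,\nu)$. If $\zeta\ge Z$, we are done. Otherwise, let $W_t=W+t\,e\otimes e$ and $T=2Z-\zeta$. We have $F(W_t)\ge0$ for $t\ge0$. Applying \eqref{eq:star} to $W_t-F(W_t)I$ gives $\frac d{dt}F(W_t)\ge c_*/(1+(\zeta+t)_+^2)$. With $\zeta_-=\max(-\zeta,0)$, we obtain
\[
G_a(W)+sT\ge G_a(W_T)\ge F(W_T)\ge c_*\int_\zeta^{2Z}\frac{dy}{1+y_+^2}\ge c_*\zeta_-+\frac{c_*}{5Z}.
\]
Since $T\le2Z+\zeta_-$, this gives $G_a(W)+s\zeta\ge(c_*-2s)\zeta_-+3\beta\sqrt s-2\beta\sqrt s\ge\beta\sqrt s$.
\end{proof}

\section{A Priori Estimates}\label{S:est}

\subsection{The Laplacian Estimate}\label{S:lap}

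In this subsection $\K=\R$ or $\C$, and $N$ is the real dimension of $\K^n$. Let $\mathcal S_ru$ and $\mathcal B_ru$ be the means of $u$ over spheres and balls of radius $r$. Define the radial average
\[
u_r=\frac2{r^2}\int_0^rt\,\mathcal B_tu\,dt .
\]
The identity $\frac d{dt}\mathcal S_tu=\frac tN\mathcal B_t\Delta u$ gives
\begin{equation}\label{eq:green}
\Delta u_r=\frac{2N}{r^2}(\mathcal S_ru-u).
\end{equation}
By approximation, this holds for continuous $u$ in the sense of distributions. In particular, $u_r\in C^2$ when $u$ is H\"older continuous.

Let $u$ be a viscosity solution of \eqref{eq:main}. For positive definite $a\in\N$, the inequality $a\cdot Hu\ge h(a)\psi$ holds in the viscosity sense, and hence in the sense of distributions. It extends to all $a\in\N$ by the concavity of $h$ along the segment from $a$ to $I/n$. Thus $u$ is subharmonic and $Hu_r\in\psi_r\overline\A$. Since $u\le u_r\le\mathcal S_ru$, equation \eqref{eq:green} gives
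\begin{equation}\label{eq:S}
0\le S_r\coloneqq\frac{u_r-u}{r^2}\le\frac{\Delta u_r}{2N}\le\tr Hu_r .
\end{equation}

\begin{fthm}\label{T:lap}
Let $\alpha_*<\alpha<1$, and let $u$ be a viscosity solution of \eqref{eq:main} in $B_2$ with $\|u\|_{C^{1,\alpha}(B_2)}\le K$. Then $0\le\Delta u\le C$ in $B_{1/2}$, where $C=C(n,p,\alpha,K,\inf\psi,\|\psi\|_{C^2})$.
\end{fthm}

\begin{proof}
Constants may now depend on the listed data. Fix $\epsilon\in(0,1)$, $\delta\in(0,\frac12)$, and a ball $B=B_d(z_0)$ with $\overline B\subset B_1$. We claim that
\begin{equation}\label{eq:absorb}
S_\delta(z_0)\le\epsilon\sup_BS_\delta+C_\epsilon d^{-q},
\end{equation}
where $q$ does not depend on $\epsilon$, and neither $q$ nor $C_\epsilon$ depends on $\delta$ or $B$.

First, we choose a second scale $r$. We have $\mathcal S_ru-u\le Cr^{1+\alpha}$. By \eqref{eq:green} and \eqref{eq:cone}, $W=Hu_r/\psi_r$ satisfies $|W|\le L\coloneqq Cr^{\alpha-1}$. Put
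\[
\gamma=c_1(\inf\psi)L^{-m}=cr^{m(1-\alpha)} .
\]
Since $|\psi_s-\psi|\le Cs^2$ and $h$ is bounded, there is $C_1$ such that
\begin{equation}\label{eq:err}
a\cdot Hu_s-h(a)\psi\ge\psi_s\,G_a(Hu_s/\psi_s)-C_1s^2\ge-C_1s^2
\end{equation}
for all $a\in\N$ and $s<\frac12$. Fix $C_2>\max(16,2C_1)$. The assumption $\alpha>\alpha_*$ says that $m(1-\alpha)<1+\alpha$. So we can take $r=c_\epsilon d^{q_0}<\frac12$, with $q_0$ independent of $\epsilon$, such that
\begin{equation}\label{eq:r}
L\ge L_1,\qquad C_1r^2\le\frac\gamma4,\qquad u_r-u\le\frac{\epsilon\gamma d^2}{C_2}\ \text{ on }\overline B.
\end{equation}

Second, let $\Sigma=1+\sup_BS_\delta$ and $\Lambda=C_2\delta^2\Sigma/(\gamma d^2)$. Consider the test function
\[
U=(u_\delta-u)+\Lambda\Bigl(u_r-u-\frac\gamma8|z-z_0|^2\Bigr).
\]
We have $U(z_0)\ge\delta^2S_\delta(z_0)\ge0$. On $\partial B$ we have $U\le\delta^2\Sigma(1+\epsilon-C_2/8)<0$. So $U$ attains its maximum at a point $z_1\in B$, and by \eqref{eq:r},
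\begin{equation}\label{eq:move}
S_\delta(z_0)\le S_\delta(z_1)+\epsilon\Sigma .
\end{equation}

Third, up to an additive constant, the $C^2$ function $(1+\Lambda)^{-1}\bigl(u_\delta+\Lambda u_r-\frac{\Lambda\gamma}8|z-z_0|^2\bigr)$ touches $u$ from below at $z_1$. Its Hessian is therefore not in $\psi\A$. Hence there is $a\in\N$ such that, at $z_1$,
\begin{equation}\label{eq:touch}
\bigl[a\cdot Hu_\delta-h(a)\psi\bigr]+\Lambda\Bigl[a\cdot Hu_r-h(a)\psi-\frac\gamma4\Bigr]\le0 .
\end{equation}
We apply Proposition~\ref{P:dich} to $a$ and $W$. If $G_a(W)\ge c_1L^{-m}$, then the second bracket is at least $\gamma/2$ by \eqref{eq:err} and \eqref{eq:r}. This gives $\Lambda\gamma/2\le C_1\delta^2$, which contradicts $C_2>2C_1$. So $\tau(a)\ge L^{-q_1}$. The second bracket is always at least $-\gamma/2$, and $Hu_\delta\in\Gamma_k$. By \eqref{eq:S} and \eqref{eq:touch},
\[
L^{-q_1}S_\delta(z_1)\le\tau(a)\tr Hu_\delta\le a\cdot Hu_\delta\le C+\frac{C_2\delta^2\Sigma}{2d^2}\le\frac C{d^2}.
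\]
In the last step we used that $\delta^2\Sigma\le1+\osc u$. Together with \eqref{eq:move}, this proves \eqref{eq:absorb} with $q=2+q_0q_1$.

Last, let $\Theta=\sup_{B_1}(1-|z|)^qS_\delta$, which is finite. Take $d=(1-|z_0|)/2$ and $\epsilon=2^{-q-1}$ in \eqref{eq:absorb}. We get $\Theta\le\Theta/2+C$, so $S_\delta\le C$ on $B_{1/2}$ uniformly in $\delta$. As $\delta\to0$, the functions $S_\delta$ converge in the sense of distributions to a positive dimensional multiple of $\Delta u$. This finishes the proof.
\end{proof}

\subsection{Higher Order Estimates}

\begin{proof}[Proof of Theorem~\ref{T:reg}]
We may assume that $\alpha<1$. The statement is local, and the rescaling $u(Rz)/R^2$ preserves the form of the equation. By Theorem~\ref{T:lap}, $\Delta u$ is locally bounded. So $u\in W^{2,q}_{\rm loc}$ for every finite $q$, and $u$ is twice differentiable almost everywhere. At such points $Hu\in\psi\,\partial\A$, and $|Hu|\le\tr Hu\le C$ locally.

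Let $\N'$ be the set of matrices $DF(W)$ with $W\in\partial\A$ and $|W|\le C/\inf\psi$. It is a compact set of positive definite matrices, and
\[
\min_{a\in\N'}\bigl(a\cdot Hu-h(a)\psi\bigr)=0
\]
almost everywhere. By Bony's maximum principle, this also holds in the viscosity sense. In both the real and the complex case, it is a concave and uniformly elliptic equation for the real Hessian, with Lipschitz dependence on $z$. (Reductions of this kind are due to Y.~Wang \cite{Wa}.) The Evans--Krylov--Caffarelli theorem \cite[Theorems 6.6 and 8.1]{CC} gives $u\in C^{2,\alpha'}_{\rm loc}$ for some $\alpha'>0$. Schauder theory for the elliptic equation $P(Hu/\psi)=0$ then gives $u\in C^\infty$.
\end{proof}

\subsection{The $C^1$ Estimate over the Reals}

For the rest of this section, $\K=\R$, $\psi\equiv1$, and $u$ is smooth with $D^2u\in\partial\A$. Let $a=DF(D^2u)$ and $\cL=a^{ij}\partial_i\partial_j$. Then $\tr a=1$, $\cL u=h(a)\ge0$ and $\cL u_j=0$. At a given point we take $D^2u$ diagonal with $\lambda_1\ge\dots\ge\lambda_n$, so that $a_1\le\dots\le a_n$. The following lemma is standard (compare \cite{CW}) and holds for every $m$.

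\begin{flemma}\label{L:grad}
If $u$ is a smooth solution on $\overline{B_1}$, then $|Du(0)|\le C(1+\osc_{B_1}u)$.
\end{flemma}

\begin{proof}
Normalize $\max u=0$. Put $\omega=1+\osc u$, $v=\omega-u\in[\omega,2\omega]$ and $\eta=1-|z|^2$. At a positive maximum of $\eta^2|Du|^2/v$,
\[
D\log|Du|^2=-\frac{2D\eta}\eta-\frac{Du}v .
\]
Suppose that $\eta|Du|\ge16\omega$ there. Taking the inner product with $Du$ gives $\lambda_n\le-|Du|^2/(8\omega)$. Write $|X|_a^2=a(X,X)$. Since $a_n\ge1/n$ and $\cL u\ge0$,
\[
0\ge2\cL\log\eta+\frac{2\sum_ia_i\lambda_i^2}{|Du|^2}-\Bigl|\frac{2D\eta}\eta+\frac{Du}v\Bigr|_a^2+\frac{|Du|_a^2}{v^2}
\ge\frac{|Du|^2}{32n\omega^2}-\frac{C|Du|}{\eta\omega}-\frac C{\eta^2}.
\]
So $\eta|Du|\le C\omega$ at the maximum point, and the lemma follows.
\end{proof}

\subsection{The $C^2$ Estimate over the Reals}

We first construct a cutoff function from the solution itself.

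\begin{flemma}\label{L:cut}
Let $m=1$, and let $u$ be a smooth solution on $\overline{B_2}$ with $|Du|\le M$, where $M\ge1$. There is a smooth function $\eta$ on $\overline{B_1}$ such that:
\begin{enumerate}
\item $\eta(0)\ge1$, $\eta\le2$, $\eta<0$ on $\partial B_1$, and $|D\eta|\le e^{CM^2}$;
\item $\cL\eta\ge-8$ everywhere, and $\cL\eta>0$ wherever $a_1\le e^{-CM^2}$.
\end{enumerate}
\end{flemma}

\begin{proof}
Let $K\ge1$ be chosen below, and set $R=\beta/K$, $T=4KM/\beta$ and $\epsilon=Re^{-T}$. With $d\nu$ the uniform probability measure on the unit sphere, define
\[
w(z)=\frac1T\int_{S^{n-1}}\int_\epsilon^R\bigl(u(z+r\nu)-u(z)\bigr)\frac{dr}{r^2}\,d\nu .
\]
Since $u$ is subharmonic, $0\le w\le M$. Also $|Dw|\le2M/(T\epsilon)$. Fix $z$ and put $a=a(z)$. As $a\cdot D^2u(z)=h(a)$,
\begin{equation}\label{eq:Lw}
\cL w(z)=\frac1T\int_{S^{n-1}}\int_\epsilon^RG_a\bigl(D^2u(z+r\nu)\bigr)\frac{dr}{r^2}\,d\nu,
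\end{equation}
and the integrand is nonnegative.

Suppose that $a_1\le K^2\epsilon^2$, and let $e$ be a corresponding unit eigenvector. For $|\nu-e|\le\theta_0$, apply Proposition~\ref{P:rank} with $s=K^2r^2$. We get
\[
\int_\epsilon^RG_a\bigl(D^2u(z+r\nu)\bigr)\frac{dr}{r^2}
\ge\int_\epsilon^R\Bigl(\frac{\beta K}r-K^2\frac{d^2}{dr^2}u(z+r\nu)\Bigr)dr
\ge\beta KT-2K^2M=\frac{\beta KT}2 .
\]
So \eqref{eq:Lw} gives $\cL w(z)\ge c_2K$ with $c_2=c_2(n,p)\in(0,1)$. Now take $K=9M/c_2$ and
\[
\eta=1+\frac wM-4|z|^2 .
\]
Then $T=CM^2$ and $K^2\epsilon^2=\beta^2e^{-2T}$, and all the stated properties hold.
\end{proof}

\begin{fthm}\label{T:C2}
Under the assumptions of Lemma~\ref{L:cut}, $|D^2u(0)|\le e^{CM^2}$.
\end{fthm}

\begin{proof}
We follow Pogorelov's argument in the form of \cite{CW,G1}. Let $b=1/(4M^2)$. Consider the maximum of $\eta^6u_{\xi\xi}e^{b|Du|^2/2}$ over unit vectors $\xi$ and points with $\eta>0$. It is positive, because $\Delta u>0$. At the maximum point, we may take $D^2u$ diagonal and $\xi=e_1$. The first derivative condition is
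\begin{equation}\label{eq:first}
\frac{u_{11i}}{\lambda_1}+\frac{6\eta_i}\eta+bu_i\lambda_i=0 .
\end{equation}
Let $J=\{i:a_i\ge5a_1\text{ and }\lambda_i\ge-\lambda_1/5\}$. We differentiate $F(D^2u)=0$ twice. The concavity of $F$ and the usual formula for the second derivatives of a symmetric function give
\[
\cL u_{11}\ge2\sum_{i\in J}\frac{a_i-a_1}{\lambda_1-\lambda_i}u_{11i}^2\ge\frac43\sum_{i\in J}\frac{a_iu_{11i}^2}{\lambda_1}.
\]
Put $E=\sum_ia_i\lambda_i^2$. The second derivative condition gives
\begin{equation}\label{eq:second}
0\ge\frac43\sum_{i\in J}\frac{a_iu_{11i}^2}{\lambda_1^2}-\sum_ia_i\Bigl(\frac{u_{11i}^2}{\lambda_1^2}+\frac{6\eta_i^2}{\eta^2}\Bigr)+\frac{6\cL\eta}\eta+bE .
\end{equation}
For $i\in J$, we use \eqref{eq:first} in the form
\[
\frac{6\eta_i^2}{\eta^2}\le\frac{u_{11i}^2}{3\lambda_1^2}+\frac b{12}\lambda_i^2 .
\]
For $i\notin J$, we have $a_i\le25E/\lambda_1^2$, and we use \eqref{eq:first} in the form
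\[
\frac{u_{11i}^2}{\lambda_1^2}\le\frac{72\eta_i^2}{\eta^2}+\frac b2\lambda_i^2 .
\]
So \eqref{eq:second} becomes
\[
0\ge\frac{6\cL\eta}\eta+\Bigl(\frac b2-\frac{C|D\eta|^2}{\eta^2\lambda_1^2}\Bigr)E .
\]
There are two cases. If the bracket is less than $b/4$, then $\eta\lambda_1\le CM|D\eta|\le e^{CM^2}$. Otherwise $0\ge6\cL\eta/\eta+ba_1\lambda_1^2/4$. Then $\cL\eta<0$, so $a_1>e^{-CM^2}$ by Lemma~\ref{L:cut}, and $\eta\lambda_1^2\le192/(ba_1)\le e^{CM^2}$.

In both cases, the maximum is at most $e^{CM^2}$. Since $\eta(0)\ge1$ and $|D^2u|\le n\lambda_1$, this finishes the proof.
\end{proof}

\section{Regularity and Singular Solutions}\label{S:fin}

In this section $\psi\equiv1$. We use the following theorem of Trudinger \cite{Tr}; see also Guan \cite{G2}. Let $f$ be smooth, symmetric, positive, concave and homogeneous of degree one in $\Gamma_k$. Assume that $f_i>0$ and that $f$ extends continuously by $0$ to $\partial\Gamma_k$. Then, on a ball in $\R^n$ and for any smooth boundary data, the equation $f(D^2v)=1$ has a smooth solution with $D^2v\in\Gamma_k$.

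\begin{flemma}\label{L:approx}
Let $\K=\R$. A viscosity solution $u$ that is continuous on a closed ball is a uniform limit of smooth solutions on that ball.
\end{flemma}

\begin{proof}
On $\Gamma_k$, let $f(\lambda)=\sup\{t>0:\lambda/t\in\A\}$. By \eqref{eq:cone} and convexity, $\A+\Gamma_k\subset\A$. So $f$ is positive, finite, concave and homogeneous, and $\{f=1\}=\partial\A$. It tends to $0$ at $\partial\Gamma_k$, because $\overline\A\subset\Gamma_k$. On $\partial\A$, the vector $DP$ is a nonzero element of the dual cone of $\Gamma_k$, so $\lambda\cdot DP>0$. Hence $f$ is smooth and $f_i>0$.

Let $v$ solve $f(D^2v)=1$ with smooth boundary data close to $u$. For $\epsilon>0$, the Hessian of $v+\epsilon|z|^2$ lies in $\A$, and the Hessian of $v-\epsilon|z|^2$ lies outside $\overline\A$. By the definition of a viscosity solution, $u-v-\epsilon|z|^2$ has no interior minimum and $u-v+\epsilon|z|^2$ has no interior maximum. Letting $\epsilon\to0$, we see that $|u-v|$ is bounded by its boundary values.
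\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:real}]
For smooth solutions, the estimate follows from Lemma~\ref{L:grad}, Theorem~\ref{T:C2} and the rescaling $u(Rz)/R^2$. By Lemma~\ref{L:approx}, every viscosity solution is then locally $C^{1,1}$. It is smooth by Theorem~\ref{T:reg}, and so it satisfies the estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sing}]
We perturb the examples of Pogorelov and B\l ocki. Choose $r$ with
\[
x_{r-m}>x_{r-m+1}=\dots=x_r,\qquad1\le m\le r\le k-1.
\]
After subtracting a multiple of $|z|^2$, we may assume that $x_r=0$. This may violate the normalization $x_{k-1}\ge0$, which is not needed below. Write $P=\sum_jc_j\sigma_j$, where $c_j$ is a positive multiple of $p^{(j)}(0)$. Then
\[
c_{r+1}>0,\qquad c_r=\dots=c_{r-m+1}=0,\qquad c_{r-m}<0 .
\]

First, we solve $P(Hu)=0$. Let $\rho=|(z_1,\dots,z_r)|$, $t=\operatorname{Re}z_{r+1}$, $\vartheta=2m/(m+1)$ and $s=\rho^{2-\vartheta}$. We look for a solution of the form
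\[
u=\rho^\vartheta g(s,t)=s^mg(s,t).
\]
Put $\mathcal D=\vartheta+(2-\vartheta)s\partial_s$, so that $\rho\,\partial_\rho u=\rho^\vartheta\mathcal Dg$. Let $(\kappa,\mathcal E)=(1,\mathcal D^2-\mathcal D)$ in the real case and $(\kappa,\mathcal E)=(\frac12,\mathcal D^2)$ in the complex case. For $\rho>0$, the matrix $Hu$ has the eigenvalue $s^{-1}\mathcal Dg$ repeated $r-1$ times, the eigenvalue $0$ repeated $n-r-1$ times, and the two eigenvalues of
\[
\kappa\begin{pmatrix}s^{-1}\mathcal Eg&s^{(m-1)/2}\mathcal Dg_t\\ s^{(m-1)/2}\mathcal Dg_t&s^mg_{tt}\end{pmatrix}.
\]
Each $\sigma_j(sHu)$ is a polynomial in $s$, $\mathcal Dg$, $\mathcal Eg$, $\mathcal Dg_t$ and $g_{tt}$ which is affine in $g_{tt}$, and it vanishes for $j>r+1$. Therefore
\[
s^{r-m}P(Hu)=c_{r+1}\kappa^2(\mathcal Dg)^{r-1}\bigl(\mathcal Eg\cdot g_{tt}-(\mathcal Dg_t)^2\bigr)
+c_{r-m}\,\sigma_{r-m}(\mathcal Dg,\dots,\mathcal Dg,\kappa\mathcal Eg)+s\mathcal R,
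\]
where $\mathcal R$ is a polynomial of the same kind.

We prescribe $g(s,0)=1$ and $g_t(s,0)=0$. On $t=0$ we then have $\mathcal Dg=\vartheta$. Also $\mathcal Eg=\vartheta(\vartheta-1)$ in the real case and $\mathcal Eg=\vartheta^2$ in the complex case. So $\mathcal Eg>0$ unless $\K=\R$ and $m=1$. Near $s=0$, the equation can thus be solved analytically for $g_{tt}$. The Cauchy--Kovalevskaya theorem gives an analytic solution $g$ near $(0,0)$.

Second, we check the branch. Near the origin and for $\rho>0$, the eigenvalues of $Hu$ are $(\lambda_1,\dots,\lambda_r,\lambda_{r+1},0,\dots,0)$. The first $r$ are comparable to $1/s$ and positive, and $\lambda_{r+1}=O(s^m)$. Since $x_r=0$, the origin lies in $\overline{\A_{p^{(r)}}}$, and so does $(1,0,\dots,0)$. At the latter point $P_{1\cdots r}=c_{r+1}>0$, so it lies in $\A_{p^{(r)}}$. By \eqref{eq:proj}, $(\lambda_1,\dots,\lambda_r,1,0,\dots,0)\in\A$ for small $s$. As the $(r+1)$-th entry decreases from $1$ to $\lambda_{r+1}$, the affine function $P$ stays positive until it vanishes at the endpoint. Hence $Hu\in\partial\A$.

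Third, we consider the points with $\rho=0$. There $u=0$, and $u$ is comparable to $\rho^\vartheta$ nearby with $\vartheta<2$. So no $C^2$ function touches $u$ from above. If $\phi$ touches $u$ from below, then the last $n-r$ diagonal entries of $H\phi$ are nonpositive. If $H\phi\in\A$, then its diagonal is in $\A$, and \eqref{eq:proj} gives $0\in\A_{p^{(r)}}$. This is false because $x_r=0$. So $u$ is a viscosity solution.

Last, $|Du|\le C\rho^{\vartheta-1}$ and $|D^2u|\le C\rho^{\vartheta-2}$ for $\rho>0$, and $\vartheta-1=\alpha_*$. Thus $u\in C^{1,\alpha_*}$ if $m\ge2$, and $u$ is Lipschitz if $m=1$. The growth of $u$ at $\{\rho=0\}$ shows that it is no more regular than stated. This finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:real}]
If $m=1$, the bound is Theorem~\ref{T:real}. Let $m\ge2$. By Lemmas~\ref{L:approx} and~\ref{L:grad}, the solution of Theorem~\ref{T:sing} is a limit of smooth solutions with locally bounded $C^1$ norms. An interior Hessian bound would make it $C^{1,1}$, which it is not.
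\end{proof}

\end{document}
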